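\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mis}{\mathsf{m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cut}{\mathrm{Cut}}
\newcommand{\Abn}{\mathrm{Abn}}
\newcommand{\MCP}{\mathrm{MCP}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator*{\osc}{osc}

\title[Measure contraction and regularity of geodesics]{Measure contraction and the regularity of sub-Riemannian geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a complete sub-Riemannian manifold with a measure contraction property, all minimizing geodesics are smooth away from their endpoints. If the structure is real-analytic, they are all normal. No assumption is made on the rank, the step or the abnormal curves. The proof is an improvement of flatness for the distance functions from the two ends of a geodesic.

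As an application, in the analytic case, and thus in every Carnot group, a measure contraction or Brunn-Minkowski inequality implies that geodesics do not branch, that the minimizing Sard conjecture holds, and that the Monge problem is well posed. A single strictly abnormal minimizer rules out all such inequalities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{BR}, Barilari and Rizzi established interpolation inequalities for optimal transport on \emph{ideal} sub-Riemannian manifolds, the complete ones whose abnormal minimizers are all constant. We recall one consequence. Let $M$ have dimension $n$, distance $d$ and a smooth positive measure $\mis$. Let $Z_t(A,B)$ be the set of positions at time $t\in[0,1]$ of minimizing geodesics from $A$ to $B$, and let
\[
\beta_t(x,y)=\limsup_{r\downarrow0}\frac{\mis(Z_t(x,\mathcal B_r(y)))}{\mis(\mathcal B_r(y))}
\]
be the distortion coefficient, where $\mathcal B_r(y)$ is the metric ball. In the ideal case, by \cite[Thm.~9]{BR}, the bound $\beta_t\ge t^N$ off the cut locus is equivalent to the Brunn-Minkowski inequality
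\begin{equation}\label{eq:BM}
\mis(Z_t(A,B))^{1/n}\ge(1-t)^{N/n}\mis(A)^{1/n}+t^{N/n}\mis(B)^{1/n}
\end{equation}
for non-empty Borel sets, and also to its special case
\begin{equation}\label{eq:MCP}
\mis(Z_t(x,B))\ge t^N\mis(B),
\end{equation}
the measure contraction property $\MCP(0,N)$. The authors asked whether Carnot groups satisfy \eqref{eq:BM}, and how abnormal minimizers fit into the theory \cite[Sec.~1.5, 1.6]{BR}.

Abnormal minimizers are of two kinds. Those which are also normal can coexist with these inequalities \cite{BKS,BaR}. The \emph{strictly} abnormal ones, discovered by Montgomery \cite{Mo}, do not solve the geodesic equation, and they are behind the two classical problems of the subject.

The first problem is the regularity of geodesics. Minimizers have no corners \cite{HL}, and in the analytic case they are analytic on an open dense set of times \cite{Su}. However, they need not be smooth \cite{CJM}, and even for analytic structures they can branch and have interior singularities \cite{RSS}.

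The second is the minimizing Sard conjecture \cite{RT,Ag}. It predicts that the set $\Abn(x)$ of endpoints of abnormal minimizers from $x$, and hence the cut locus $\cut(x)$, is negligible. It has been proved in several classes, among them Carnot groups of step at most three \cite{LMOPV}, distributions of corank two \cite{Ri3} and some metabelian groups \cite{LLNPR}.

Because of these two problems, negligibility of the cut locus or absence of branching is commonly added as a separate hypothesis when one works with \eqref{eq:MCP}, see \cite{Ri1,CM}. This paper addresses the following question:
\begin{center}
\emph{Does a measure contraction inequality, by itself,\\ force sub-Riemannian geodesics to be regular?}
\end{center}
We show that it does.

\subsection{Regularity of geodesics}
We only need a weak form of \eqref{eq:MCP}.

\begin{definition}\label{d:MCP}
We say that $(M,d,\mis)$ has the \emph{weak measure contraction property} if, for every $x\in M$ and every compact $K\subset M\setminus\{x\}$, there is $N$ such that \eqref{eq:MCP} holds for all open sets $B\subset K$ and all $t\in[1/2,1]$.
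\end{definition}

This is implied by \eqref{eq:BM}, and by Ohta's measure contraction property \cite{Oh} with any curvature parameter and any finite dimension parameter.

\begin{theorem}[Smoothness]\label{t:smooth}
Let $M$ be a complete smooth sub-Riemannian manifold with the weak measure contraction property. Then every minimizing geodesic $\gamma:[0,1]\to M$ is of class $C^\infty$ on $(0,1)$. Moreover, it is locally normal on an open dense set of times.
\end{theorem}

\begin{theorem}[Normality]\label{t:normal}
Let $M$ be a complete real-analytic sub-Riemannian manifold with the weak measure contraction property. Then every minimizing geodesic is normal. In particular, minimizing geodesics are analytic up to their endpoints, and they do not branch.
\end{theorem}

The rank may vary, the step is arbitrary, and $\mis$ need not be analytic. One cannot conclude that the structure is ideal, as corank one Carnot groups show \cite{BKS}. The theorems are also not purely metric facts: $(\R^n,\ell^\infty)$ satisfies \eqref{eq:BM} and has branching geodesics with corners. Theorem~\ref{t:normal} can be compared with Deng's theorem that finite-dimensional $\mathrm{RCD}$ spaces are non-branching \cite{De}. That result relies on the Bochner inequality, which is not available here.

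\subsection{Cut locus and optimal transport}

\begin{theorem}[Minimizing Sard property]\label{t:sard}
Under the assumptions of Theorem~\ref{t:normal}, for every $x\in M$ the sets $\Abn(x)\subset\cut(x)$ have Hausdorff dimension at most $n-1$ in local charts.
\end{theorem}

This gives a characterization of \eqref{eq:MCP} with no hypothesis on abnormal minimizers.

\begin{theorem}[Equivalence]\label{t:equiv}
Let $M$ be a complete real-analytic sub-Riemannian manifold with a smooth measure $\mis$, and let $N>1$. The following are equivalent:
\begin{itemize}
\item[(i)] for every $x$, the set $\cut(x)$ is negligible and $\beta_t(x,y)\ge t^N$ for all $y\notin\cut(x)$ and $t\in[0,1]$;
\item[(ii)] inequality \eqref{eq:MCP} holds for all $x$, all Borel sets $B$ and all $t\in[0,1]$;
\item[(iii)] any two compactly supported probability measures $\mu_0=\rho_0\mis$ and $\mu_1$ are joined by a unique Wasserstein geodesic, it is induced by a map, and for $t<1$ it satisfies $\mu_t=\rho_t\mis$ with $\|\rho_t\|_\infty\le(1-t)^{-N}\|\rho_0\|_\infty$.
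\end{itemize}
\end{theorem}

\subsection{Carnot groups}
Left-invariant structures are complete and analytic. We thus obtain the following information on the question of \cite[Sec.~1.5]{BR}.

\begin{cor}
Let $G$ be a Carnot group, or any sub-Riemannian Lie group, which satisfies \eqref{eq:BM} or \eqref{eq:MCP} for some $N$. Then $G$ has no strictly abnormal minimizers, it satisfies the minimizing Sard conjecture, and the quadratic Monge problem is well posed on $G$ in the sense of Theorem~\ref{t:equiv}(iii).
\end{cor}

The closest earlier work is that of Borza and Rizzi \cite{BoR}. They showed that measure contraction fails for the Martinet structure, and they transferred the failure through quotients and tangent cones, in particular to the Engel group. Rizzi and Zhang \cite{RZ} found a failure in step two, by showing that the sub-Laplacian of the squared distance is unbounded. In the positive direction, Badreddine and Rifford \cite{BaR} proved measure contraction for compact analytic structures of step two and for Carnot groups whose distance is locally Lipschitz off the diagonal. There, regularity of the distance is used to obtain the inequality. We go from the inequality to regularity, with no reduction to a model structure.

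\subsection{Strategy}
Measure contraction enters only through an upper bound on the sub-Laplacians of the distances from the two ends of a geodesic. We study these two functions on thin boxes around the geodesic, adapted to the variations of a smooth reference control. If they are nearly affine on a box, a Hopf-Cole transformation turns the eikonal equation and the sub-Laplacian bound into linear hypoelliptic inequalities. In the limit, the two functions become a single harmonic function on a free nilpotent group. Its smoothness gives flatness on a box which is much thinner and only slightly shorter, and we iterate.

Several ingredients are classical. The use of two distance functions and of the minimum principle goes back to \cite{CG,AG}. Improvement of flatness by compactness is due to De Giorgi, see also \cite{Sa}. The passage to a free nilpotent group is a variant of the Rothschild-Stein lifting \cite{RS}.

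\subsection{Afterwords}
Our results are conditional on measure contraction, and they do not settle the minimizing Sard conjecture for Carnot groups which lack it. The converse of Theorem~\ref{t:normal} is false, since all minimizers of the Engel group are normal.

\smallskip\noindent\textbf{Open questions.}
\begin{itemize}
\item[(i)] Do normality and the minimizing Sard property follow from measure contraction for structures which are only smooth?
\item[(ii)] Can \eqref{eq:BM}, with the same $N$, be added to the list in Theorem~\ref{t:equiv}?
\end{itemize}

\section{Preliminaries}

\subsection{Sub-Riemannian geometry}
We refer to \cite{ABB,Ri2} for the facts in this subsection. The structure is given by bracket-generating vector fields $X_1,\dots,X_m$ on a connected manifold $M$. They need not be independent. The structure is analytic if $M$ and the $X_i$ are. We write $X_u=\sum u_iX_i$ and $Xf=(X_1f,\dots,X_mf)$. The distance is the infimum of $\int|u|\,dt$ over solutions of $\dot\gamma=X_u(\gamma)$ with given endpoints. In a small chart it is H\"older continuous with exponent $1/s_0$, for some integer $s_0\geq 1$.

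A minimizer parametrized by arclength has a unique control with $|u|=1$ a.e. Let $P_t$ be the flow of $X_{u(t)}$ from time $0$ to time $t$, and let $P_t^*X_i=(P_t^{-1})_*X_i$. The minimizer is \emph{normal} on an interval if, for some $\xi\in T^*_{\gamma(0)}M$,
\begin{equation}\label{eq:normal}
u_i(t)=\langle\xi,(P_t^*X_i)(\gamma(0))\rangle,\qquad i=1,\dots,m,
\end{equation}
on that interval. Normal curves are the projections of the Hamiltonian flow. By completeness they extend to all times, and they are analytic if the structure is. A unit speed normal curve is locally calibrated: near $\gamma(0)$ there is a smooth function $S$ with
\begin{equation}\label{eq:calib}
|XS|=1,\qquad S(\gamma(t))=t,\qquad XS(\gamma(t))=u(t).
\end{equation}
As in \cite{BR}, $y\notin\cut(x)$ means that the minimizer from $x$ to $y$ is unique, is not abnormal, and has non-conjugate endpoints.

\subsection{Sub-Laplacian comparison}
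Differential inequalities are understood in the sense of distributions. A $1$-Lipschitz function $f$ satisfies $|Xf|\le1$ a.e. Moreover, for a.e.\ $y$,
\begin{equation}\label{eq:diff}
f(y)-f(y')=\int\langle Xf(y),u\rangle\,dt+o(r),
\end{equation}
uniformly over horizontal curves from $y'$ to $y$ with $\int|u|\le r$. To see this well-known fact, one can assume after lifting \cite{RS} that the $X_i$ are independent. At a Lebesgue point $y$ of $Xf$, subtract from $f$ a smooth function with the same horizontal gradient at $y$. By the doubling property \cite{NSW} and the Poincar\'e inequality \cite{Je}, the difference, which is Lipschitz, oscillates by $o(r)$ on $\mathcal B_r(y)$.

The next lemma is standard when the cut locus is negligible. We check that this assumption is not needed.

\begin{lemma}\label{l:laplace}
Assume the weak measure contraction property, and let $f=d(x,\cdot)$. Then $|Xf|=1$ a.e., and $\sum X_i^2f$ is locally bounded from above on $M\setminus\{x\}$.
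\end{lemma}

\begin{proof}
Let $y\ne x$ satisfy \eqref{eq:diff} and $|Xf(y)|\le1$. Let $\gamma:[0,1]\to M$ be any minimizer from $x$ to $y$, with control $|u|=f(y)$. Since $f(y)-f(\gamma(t))=(1-t)f(y)$, we get $|Xf(y)|=1$ and
\begin{equation}\label{eq:velocity}
\frac1{1-t}\int_t^1|u-f(y)Xf(y)|^2\to0\qquad\text{as }t\uparrow1,
\end{equation}
uniformly with respect to the choice of $\gamma$.

Let $\phi\ge0$ be smooth and supported in a fixed compact subset of $M\setminus\{x\}$. The function $\phi_t(y)=\min\{\phi(z)\mid z\in Z_t(x,y)\}$ is lower semicontinuous, and $Z_t(x,\{\phi_t>c\})\subset\{\phi>c\}$. Integrating \eqref{eq:MCP} over $c>0$ gives $\int\phi\,d\mis\ge t^N\int\phi_t\,d\mis$ for $t\ge1/2$. By \eqref{eq:velocity}, $(\phi-\phi_t)/(1-t)$ converges boundedly a.e.\ to $f\langle X\phi,Xf\rangle$. Hence
\[
\int f\langle X\phi,Xf\rangle\,d\mis\ge-N\int\phi\,d\mis .
\]
By approximation we can replace $\phi$ with $\phi/f$. This gives $\Delta f\le(N-1)/f$, where $\Delta=\sum X_i^2+(\operatorname{div}_\mis X_i)X_i$. The first order part of $\Delta f$ is locally bounded.
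\end{proof}

\section{Lifting to a free nilpotent group}

From now on we assume the weak measure contraction property.

\subsection{Distance functions along a reference control}\label{s:moving}
Let $\gamma$ be a unit speed minimizer from $x$ to $y$, with control $u$, and let $0$ be an interior time. We work in a chart centered at $\gamma(0)$. Set
\[
f^+=d(x,\cdot)-d(x,\gamma(0)),\qquad f^-=d(\gamma(0),y)-d(\cdot,y).
\]
Then $f^-\le f^+$ and $f^\pm(\gamma(t))=t$. By Lemma~\ref{l:laplace}, $|Xf^\pm|=1$ and $\pm\sum X_i^2f^\pm\le C$ near the origin. These bounds, and the H\"older constants of $f^\pm$, are uniform when the origin of time ranges in a compact set of interior times.

Let $\bar u$ be any smooth \emph{reference control}, and let $P_t$ now denote the flow of $X_{\bar u(t)}$. For $z=(z',j)\in\R^n\times\R$, define
\begin{equation}\label{eq:g}
g^\pm(t,z)=f^\pm(P_tz')-\frac12\int_0^t(1+|\bar u|^2)-j,\qquad Z_i(t)=P_t^*X_i+\bar u_i(t)\partial_j .
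\end{equation}
The extra variable $j$ records the first variation of the energy. We have $Z_ig^\pm=(X_if^\pm)\circ P_t-\bar u_i$, and therefore
\begin{equation}\label{eq:HJ}
\partial_tg^\pm+\tfrac12|Zg^\pm|^2=0,\qquad \pm\sum Z_i^2g^\pm\le C,\qquad |Zg^\pm|\le1+|\bar u|,\qquad g^-\le g^+.
\end{equation}
If $\dot z=\sum v_iZ_i(t)$, then $P_tz'(t)$ is horizontal with control $\bar u+v$. Since $f^\pm$ are $1$-Lipschitz and $2|\bar u+v|\le1+|\bar u+v|^2$, we obtain
\begin{equation}\label{eq:cost}
g^\pm(t_2,z(t_2))-g^\pm(t_1,z(t_1))\le\frac12\int_{t_1}^{t_2}|v|^2,\qquad t_1\le t_2 .
\end{equation}
Equality holds for $v=u-\bar u$ and $z(0)=0$, because then $P_tz'(t)=\gamma(t)$.

\subsection{The model}
Fix integers $s\ge3$ and $J\geq 0$. Let $H$ be the free nilpotent group of step $s$ with generators $Y_{ib}$, for $1\le i\le m$ and $0\le b\le J$. We view its Lie algebra $\h$ as the space of left-invariant vector fields, and denote its first layer by $\h_1$. Let $B_r\subset H$ be the open sub-Riemannian ball at the identity $e$ for which the $Y_{ib}$ are orthonormal. Let $Q=(-1,1)\times B_1$, and let $U$ be the unit ball of $\R^{n+1}$. Points of $Q\times U$ are written $(t,h,\zeta)$.

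A \emph{frame} is an $m$-tuple of smooth maps $A_i:[-1,1]\to\h_1$. The \emph{standard frame} is
\[
A_i^0(t)=\sum_{b=0}^Jt^bY_{ib}.
\]

\begin{definition}\label{d:pair}
A \emph{pair with error $\sigma$} consists of a frame $A$, smooth vector fields $\sZ_i=A_i(t)+R_i$ on $Q\times U$ with $R_i$ tangent to the factor $U$, and continuous functions $G^\pm$ on $Q\times U$ with $\sZ_iG^\pm\in L^\infty$, such that
\begin{itemize}
\item[(P1)] $\partial_tG^\pm+\frac12|\sZ G^\pm|^2=0$, $\ G^-\le G^+$, and $G^\pm(0,e,0)=0$;
\item[(P2)] $\pm\sum\sZ_i^2G^\pm\le\sigma$, and $\|R\|_{C^2}(1+\|\sZ G^\pm\|_\infty)\le\sigma$;
\item[(P3)] $\osc_{\zeta\in U}G^\pm(t,h,\zeta)\le\sigma$ for all $(t,h)\in Q$.
\end{itemize}
The $C^2$ norm is taken in $(h,\zeta)$, in exponential coordinates for a basis of brackets, uniformly in $t$. A control $v$ is \emph{calibrated} if the trajectory of $\sum v_i\sZ_i$ through $(e,0)$ at time $0$ exists for $|t|<1$, and $G^+=G^-=\frac12\int_0^t|v|^2$ along it.
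\end{definition}

The variable $\zeta$ absorbs the error of the nilpotent approximation, so that (P1) holds exactly.

Given a time scale $\tau$ and a width $\ell$, set
\begin{equation}\label{eq:W}
W_{ib}=\frac{\ell\tau^b}{b!}\,\partial_t^bZ_i(0).
\end{equation}
For $V\in\h$, let $\widehat V$ be the vector field obtained by substituting $W_{ib}$ for $Y_{ib}$ in brackets of length at most $s$. Define $\Phi(\exp V)=e^{\widehat V}(0)$.

\begin{lemma}[Lifting]\label{l:lift}
Let $\delta$ and $\tau\sup_{[-\tau,\tau]}(1+|\bar u|)$ be small, and let $A$ range in a bounded set of frames. Assume that $W_{ib}=O(\delta)$ in every $C^r$ norm, and that
\begin{equation}\label{eq:approx}
\ell Z_i(\tau t)-\widehat{A_i(t)}=O(\delta^s)
\end{equation}
in $C^2$ on balls of radius $O(\delta)$ around $0$, uniformly for $|t|\le1$. Let
\[
\Theta(h,\zeta)=\Phi(h)+\delta^{s-1}\zeta,\qquad G^\pm(t,h,\zeta)=\frac{\tau}{\ell^2}\,g^\pm(\tau t,\Theta(h,\zeta)).
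\]
Then there are vector fields $\sZ_i=A_i+R_i$, which are $\Theta$-related to $\ell Z_i(\tau t)$, such that {\rm(P1)} holds and
\[
\pm\sum\sZ_i^2G^\pm\le C\tau,\quad \|R\|_{C^2}\le C\delta,\quad |\sZ G^\pm|\le\frac\tau\ell(1+|\bar u|),\quad \osc_\zeta G^\pm\le C\frac{\tau}{\ell^2}\delta^{(s-1)/s_0}.
\]
\end{lemma}

\begin{proof}
Write $W_{ib}=\delta W'_{ib}$. For fixed $W'$, the expression $d\Phi(Y_{ib})-W_{ib}\circ\Phi$ is a smooth function of $(\delta,h)$. By the Campbell-Hausdorff formula \cite{RS,NSW} it vanishes to order $s+1$ at $\delta=0$. Hence it is $O(\delta^{s+1})$ in $C^2(B_1)$. Define
\[
R_i=\delta^{1-s}\big[\ell Z_i(\tau t)\circ\Theta-d\Phi(A_i(t))\big]\cdot\partial_\zeta .
\]
Then $A_i+R_i$ is $\Theta$-related to $\ell Z_i(\tau t)$. The square bracket equals $\widehat{A_i}\circ\Theta-\widehat{A_i}\circ\Phi+O(\delta^s)$, which is $O(\delta^s)$ in $C^2$. This bounds $R$. Since $\Theta$ is a submersion, the relations \eqref{eq:HJ} pull back to $Q\times U$. The last estimate follows from the H\"older continuity of $f^\pm$.
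\end{proof}

A trajectory of $\sum v_i\sZ_i$ is mapped by $\Theta$ to a trajectory of the $Z_i$ with control $\frac\ell\tau v(\cdot/\tau)$. Thus \eqref{eq:cost} also holds for $G^\pm$. Moreover, the control
\begin{equation}\label{eq:v}
v(t)=\frac\tau\ell\,(u-\bar u)(\tau t)
\end{equation}
is calibrated, provided that it is small in $L^1$.

\section{Main flatness estimate}

We write $\|w\|_r^2=\frac1{2r}\int_{-r}^r|w|^2$, and omit the subscript when $r=1$. By a \emph{linear function} we mean a homomorphism $p:H\to\R$. Then $q_i(t)=A_i(t)p$ depends only on $t$.

\begin{definition}
A pair is \emph{$\eps$-flat} with respect to the linear function $p$ if
\[
F^\pm:=\pm\Big(G^\pm-p+\frac12\int_0^t|q|^2\Big)\ge-\eps\qquad\text{on }Q\times U.
\]
\end{definition}

These bounds are one-sided: $G^+$ may be large and $G^-$ very negative. Along the trajectory of a calibrated control $v$ we have $p=\int_0^t\langle q,v\rangle$, so that $F^\pm=\pm\frac12\int_0^t|v-q|^2$. Using $F^-$ for $t>0$ and $F^+$ for $t<0$, we see that $\eps$-flatness implies
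\begin{equation}\label{eq:vq}
\|v-q\|^2\le2\eps .
\end{equation}

\subsection{Harmonic blow-up}
The first lemma recovers pointwise information from a weak limit.

\begin{lemma}\label{l:lsc}
Let $A^\nu\to A^0$ and $q^\nu\to0$ in $C^\infty$. Let $w_\nu$ be continuous and uniformly bounded on $Q$, converging weakly$^*$ to $w$, with
\[
\Big(\partial_t+\sum q_i^\nu A_i^\nu+\frac12\sum(A_i^\nu)^2\Big)w_\nu\le o(1).
\]
If $w\ge c$ a.e.\ in an open set $O\Subset Q$, and $(t_\nu,h_\nu)$ converges to a point of $O$, then $\liminf w_\nu(t_\nu,h_\nu)\ge c$.
\end{lemma}

\begin{proof}
We can assume $c=0$. Start at $(t_\nu,h_\nu)$ the diffusion on $\R\times H$ generated by the above operator. Let $\pi_\nu$ be its law after an independent time, uniformly distributed in $[0,r]$. The probability that it leaves $O$ within time $r$ is at most $\omega(r)$ for large $\nu$, where $\omega(r)\to0$ as $r\to0$.

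Convolution on the left in $H$ commutes with the operator. A further mollification in $t$ changes the inequality by an arbitrarily small amount. We can therefore apply It\^o's formula up to the exit time from $O$, and we get
\[
w_\nu(t_\nu,h_\nu)\ge\int_Ow_\nu\,d\pi_\nu-C\omega(r)-o(1).
\]
The measures $\pi_\nu$ converge weakly to the measure $\pi$ of the limit diffusion. After the initial time and before the final one, they solve the adjoint equations. The brackets of $\partial_t$ with the $A_i^0$ generate all the $Y_{ib}$, so H\"ormander's condition holds, uniformly for large $\nu$. By the subelliptic estimates \cite{Ho}, the $\pi_\nu$ have densities which are locally bounded in $C^1$ on that region, uniformly in $\nu$. These densities converge a.e.\ to that of $\pi$, hence in $L^1$ by Scheff\'e's lemma. Thus $\int_Ow_\nu\,d\pi_\nu\to\int_Ow\,d\pi\ge0$. We conclude by letting $r\to0$.
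\end{proof}

The monomials $t^b$ are independent, so $\mathcal L=\int_{-1}^1\sum_iA_i^0(t)^2\,dt$ is a sub-Laplacian on $H$.

\begin{prop}[Harmonic blow-up]\label{p:blow}
Consider a sequence of pairs with errors $\sigma$, which are $\eps$-flat with respect to $p$ (we omit the index). Assume that
\[
\eps\to0,\qquad\sigma/\eps\to0,\qquad p\to0,\qquad A\to A^0\text{ in }C^\infty .
\]
Then, along a subsequence, there is a smooth function $\Psi:B_1\to[-1,1]$, with $\mathcal L\Psi=0$ and $\Psi(e)=0$, such that
\begin{equation}\label{eq:blow}
F^\pm(t,h,\zeta)\ge\eps\big(\pm\Psi(h)-o(1)\big),
\end{equation}
locally uniformly in $Q$ and uniformly in $\zeta$. Moreover, $F^+(\cdot,\cdot,0)/\eps\to\Psi$ in measure on $Q$.
\end{prop}

\begin{proof}
\emph{Step 1: a linear inequality.} Let $D=\partial_t+\sum q_i\sZ_i$. By (P1) and (P2),
\[
|DF^\pm|=\tfrac12|\sZ F^\pm|^2,\qquad\sum\sZ_i^2F^\pm\le\sigma,\qquad F^++F^-\ge0 .
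\]
Let $\kappa=\sqrt\eps$, and let $\chi$ be a mollification, at scale $\eps^2$, of
\[
r\mapsto\kappa\big(1-e^{-\min(r,2\eps)/\kappa}\big).
\]
On $[-\eps,\infty)$ we have $0\le\chi'\le2$, $\ \chi'+\kappa\chi''\le0$, and $\chi(r)=\min(r,2\eps)+o(\eps)$. For $F=F^\pm$, the chain rule, which applies because $\sZ F$ and $\partial_tF$ are bounded, gives
\begin{equation}\label{eq:linear}
\frac12\sum\sZ_i^2\chi(F)+\frac1\kappa|D\chi(F)|\le\frac\sigma2\chi'+\frac12\Big(\chi''+\frac{\chi'}\kappa\Big)|\sZ F|^2\le\sigma .
\end{equation}

\emph{Step 2: removing $\zeta$.} Fix a probability density $\psi\in C_c^\infty(U)$, and set
\[
w^\pm(t,h)=\frac1\eps\int\chi(F^\pm(t,h,\zeta))\,\psi(\zeta)\,d\zeta .
\]
By (P3),
\begin{equation}\label{eq:w}
w^\pm=\min(F^\pm/\eps,2)+o(1)\qquad\text{uniformly on }Q\times U.
\end{equation}
In particular $w^\pm(0,e)\to0$. Since $F^++F^-\ge0$ and $F^\pm\ge-\eps$, we also have $w^++w^-\ge-o(1)$.

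The fields $A_i$ commute with integration in $\zeta$, and
\[
A_i^2=\sZ_i^2-2R_i\sZ_i-[A_i,R_i]+R_i^2 .
\]
Both $R_i$ and $[A_i,R_i]$ are tangent to $U$. We apply the last three terms to $\chi(F^\pm)$ and integrate by parts against $\psi$. By (P2) the result is $O(\sigma)$. The same holds for the term $\kappa^{-1}q_iR_i\chi(F^\pm)$, because $\chi(F^\pm)=O(\eps)$. Hence \eqref{eq:linear} yields
\begin{equation}\label{eq:kolm}
\frac12\sum A_i^2w^\pm+c\Big(\partial_t+\sum q_iA_i\Big)w^\pm\le C\frac\sigma\eps\qquad\text{for every constant }|c|\le\frac1\kappa .
\end{equation}

\emph{Step 3: the limit.} Along a subsequence, $w^\pm$ converge weakly$^*$ to functions $\Psi^\pm\ge-1$ with $\Psi^++\Psi^-\ge0$. Take $c=1/\kappa$ and $c=-1/\kappa$ in \eqref{eq:kolm}, multiply by $\kappa$, and pass to the limit. This shows that $\Psi^\pm$ do not depend on $t$. Taking $c=0$ and integrating in $t$ then gives $\mathcal L\Psi^\pm\le0$.

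By the strong minimum principle \cite[Ch.~8]{BLU}, the non-negative supersolution $\Psi^++\Psi^-$ is either zero or locally bounded away from zero in $B_1$. By \eqref{eq:kolm} with $c=1$, Lemma~\ref{l:lsc} applies to $w^++w^-$, whose value at $(0,e)$ tends to zero. This excludes the second alternative. Thus $\Psi:=\Psi^+=-\Psi^-$ satisfies $|\Psi|\le1$ and $\mathcal L\Psi=0$, and it is smooth.

Lemma~\ref{l:lsc}, applied to $w^+$ and $w^-$ separately, gives $w^\pm\ge\pm\Psi-o(1)$ locally uniformly. This implies $\Psi(e)=0$ and, by \eqref{eq:w}, the estimate \eqref{eq:blow}. Together with weak convergence, it also gives $w^+\to\Psi$ in $L^1_{\rm loc}$. Since $\Psi<2$, the last claim follows from \eqref{eq:w}.
\end{proof}

\subsection{Improvement of flatness}
Let $\theta,\lambda\in(0,1/2]$, and let $\alpha$ be the automorphism of $H$ with $\alpha_*Y_{ib}=\lambda\theta^bY_{ib}$. Then $\alpha(B_1)\subset B_\lambda$ and $\alpha_*A_i^0(t)=\lambda A_i^0(\theta t)$. The \emph{rescaling} of a pair with the standard frame is the pair with the standard frame given by the functions and fields
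\[
\frac\theta{\lambda^2}\,G^\pm(\theta t,\alpha h,\zeta),\qquad\lambda R_i(\theta t,\alpha h,\zeta).
\]
It satisfies (P1). The bounds in (P2) do not increase, and the bound in (P3) is multiplied by at most $\lambda^{-2}$. A calibrated control $v$ becomes $\frac\theta\lambda v(\theta\,\cdot)$. The functions $F^\pm$ rescale like $G^\pm$, if $p$ is replaced with $\theta\lambda^{-2}p\circ\alpha$.

\begin{prop}[Improvement of flatness]\label{p:improve}
There is $\theta\in(0,1/2]$, depending only on $m,s,J$, with the following property. For every $\lambda\in(0,1/2]$ there is $\eps_0>0$ such that, for $\eps\le\eps_0$, if a pair with the standard frame and error $\eps^2$ is $\eps$-flat and has a calibrated control with $\|v\|\le\eps^{1/4}$, then its rescaling is $\eps$-flat.
\end{prop}

It is essential that $\theta$ does not depend on $\lambda$.

\begin{proof}
By hypoellipticity there is $C_1\ge1$ with the following property. If $\mathcal L\Psi=0$ and $|\Psi|\le1$ in $B_1$, and $\Psi(e)=0$, then some linear function $p_\Psi$ of norm at most $C_1$ satisfies $|\Psi-p_\Psi|\le C_1r^2$ on $B_r$ for all $r\le1/2$. Set $\theta=1/(2C_1)$.

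Fix $\lambda$, and suppose that there is a sequence of counterexamples with $\eps\to0$. By \eqref{eq:vq} we have $q\to0$, hence $p\to0$. Let $\Psi$ be given by Proposition~\ref{p:blow}, and replace $p$ with $p+\eps p_\Psi$. This changes $\frac12\int_0^t|q|^2$ by $O(\eps\|q\|+\eps^2)=o(\eps)$. By \eqref{eq:blow}, the new functions $F^\pm$ satisfy
\[
F^\pm\ge-\eps\big(C_1\lambda^2+o(1)\big)\qquad\text{on }[-\theta,\theta]\times B_\lambda\times U.
\]
After rescaling, the lower bound becomes $-\eps(1/2+o(1))$, a contradiction.
\end{proof}

\subsection{Iteration}
We return to the minimizer of Section~\ref{s:moving}. Fix $r_0>0$ such that $\gamma$ is defined on $[-r_0,r_0]$. Given an integer $k\ge0$, we consider polynomials $\bar u$ of degree at most $k$ such that
\begin{equation}\label{eq:H}
\|u-\bar u\|_r\le a\,(r/\tau)^{k+1}\qquad\text{for all }r\in[\tau,r_0].
\end{equation}

\begin{theorem}[Main flatness estimate]\label{t:flat}
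For every $k$ there are $J\ge k$ and $\eps_0>0$, and for every $\eps\le\eps_0$ there is $\tau_*>0$, such that the following holds. Assume \eqref{eq:H} with $\tau\le\tau_*$ and $\tau^{k+1}\le a\le1$. Take $\bar u$ as reference control, set $\ell=\eps^{-1/4}a\tau$, and define $W_{ib}$ by \eqref{eq:W}. Then:
\begin{itemize}
\item[(a)] there is a polynomial $\bar q$ of degree at most $J$ with $\|u-\bar u-\bar q\|_\tau\le2\eps^{1/4}a$;
\item[(b)] $g^+(0,e^{\widehat V}(0))\ge-\ell^2/\tau$ for all $V\in\h_1$ with $|V|<1$.
\end{itemize}
The constants are uniform when the origin of time ranges in a compact set of interior times.
\end{theorem}

\begin{proof}
We choose the constants in the following order. Set
\[
s=1+5s_0(2k+5),\qquad J=s(k+1).
\]
Take $\theta$ from Proposition~\ref{p:improve}, set $\lambda=\theta^{10(k+1)(k+2)}$, and take the corresponding $\eps_0$, reduced if necessary. Fix $\eps\le\eps_0$, and finally let $\tau$ be small. We start from a box which is so wide that flatness is trivial, and we rescale it down to $(\tau,\ell)$.

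\emph{The initial scale.} We have $\tau^{k+2}\le\ell\le\tau^{1/3}$. Let $\bar\nu$ be the largest integer with $\ell_0:=\ell\lambda^{-\bar\nu}\le\tau^{1/3}$, and let $\tau_0=\tau\theta^{-\bar\nu}$. Then
\[
\lambda^{-\bar\nu}\le\tau^{-k-2},\qquad\theta^{-\bar\nu(k+1)}\le\tau^{-1/10},\qquad\ell_0\ge\lambda\tau^{1/3}.
\]
Since $\|\bar u\|_\tau\le2$, we have $|\bar u|\le C\theta^{-\bar\nu k}$ on $[-\tau_0,\tau_0]$. On this interval, therefore,
\begin{equation}\label{eq:sizes}
\tau_0(1+|\bar u|)^2\le C\tau^{4/5},\qquad\ell_0(1+|\bar u|)\le C\tau^{7/30},\qquad\tau_0/\ell_0^2\le C\tau^{7/30}.
\end{equation}
We apply Lemma~\ref{l:lift} at the scale $(\tau_0,\ell_0)$, with $\delta=\tau^{1/5}$ and the standard frame. By \eqref{eq:sizes}, the fields \eqref{eq:W} at this scale are $O(\delta)$.

The left hand side of \eqref{eq:approx} is the Taylor remainder of order $J$ of $t\mapsto\ell_0Z_i(\tau_0t)$. Its $\partial_j$ component vanishes. Each derivative of $P^*_{\tau_0t}X_i$ either produces a bracket with a new factor $\tau_0X_{\bar u(\tau_0t)}$, or differentiates a factor already present. Each factor is $O(\delta)$ together with its derivatives, and it survives at most $k$ differentiations. Hence every term of the derivative of order $J+1$ contains at least $s$ factors. This proves \eqref{eq:approx}.

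We obtain a pair for which the bounds in (P2) are $O(\delta)$, and the bound in (P3) is $O(\tau^{2k+5})$. Moreover $g^\pm$ are bounded, so $G^\pm=O(\tau^{7/30})$. Thus the pair is $\eps$-flat with respect to $p=0$.

\emph{The induction.} We rescale $\bar\nu$ times. The bound in (P3) grows by at most $\lambda^{-2\bar\nu}\le\tau^{-2k-4}$. Hence all the pairs have error at most $\eps^2$, if $\tau$ is small. When $\nu$ steps remain, the scale is $(\tau\theta^{-\nu},\ell\lambda^{-\nu})$. By \eqref{eq:H}, the control \eqref{eq:v} at that scale satisfies
\[
\|v\|\le\frac{\tau\theta^{-\nu}}{\ell\lambda^{-\nu}}\,a\,\theta^{-\nu(k+1)}=\eps^{1/4}(\lambda\theta^{-k-2})^\nu\le\eps^{1/4}.
\]
In particular it is calibrated. By Proposition~\ref{p:improve}, all the pairs are $\eps$-flat.

Let $p,q$ correspond to the last pair. Then $q$ is a polynomial of degree at most $J$, and \eqref{eq:vq} gives (a) with $\bar q=\frac\ell\tau q(\cdot/\tau)$. It also gives $|p|\le C\eps^{1/4}$ on $B_1$. Hence $G^+(0,\exp V,0)\ge-C\eps^{1/4}-\eps\ge-1$, which is (b).
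\end{proof}

\section{Smoothness: proof of Theorem~\ref{t:smooth}}

\subsection{Regularity of the control}
Fix $k$. Assume \eqref{eq:H}, with $\tau$ and $a$ as in Theorem~\ref{t:flat}, and let $\bar q$ be given by (a). For small $\eps$ we have $\|\bar q\|_\tau\le2a$. Let $\bar u'$ be the sum of $\bar u$ and the Taylor polynomial of degree $k$ of $\bar q$ at $0$. For $\rho\in(0,1)$ and $r\in[\rho\tau,\tau]$,
\[
\|u-\bar u'\|_r\le2\eps^{1/4}\rho^{-1/2}a+Ca\,(r/\tau)^{k+1},
\]
while for $r\in[\tau,r_0]$ we have $\|u-\bar u'\|_r\le Ca\,(r/\tau)^{k+1}$. Here $C$ depends only on $k$ and $J$.

Choose $\rho$ with $(C+1)\rho^{1/2}\le1$, and then $\eps\le\eps_0$ with $2\eps^{1/4}\le\rho^{k+3/2}$. Then $\bar u'$ satisfies \eqref{eq:H} with $(\tau,a)$ replaced by $(\rho\tau,\rho^{k+1/2}a)$, and the condition $\tau^{k+1}\le a\le1$ is preserved.

Since $|u|=1$, condition \eqref{eq:H} holds with $\bar u=0$, $a=1$ and $\tau=\tau_*$. Iterating, we find
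\[
\inf_{\deg\bar u\le k}\|u-\bar u\|_r\le Cr^{k+1/2}\qquad\text{for all small }r,
\]
locally uniformly with respect to the origin of time. By Campanato's theorem \cite{Ca}, $u$ is locally of class $C^{k,1/2}$. As $k$ is arbitrary, $u$ and $\gamma$ are smooth at all interior times.

\subsection{Normal arcs}
We can now take $u$ itself as reference control. With this choice, let
\[
E(t)=\spn\{\partial_t^bZ_i(t)|_{z=0}\mid 1\le i\le m,\ b\ge0\}\subset\R^{n+1}.
\]

\begin{lemma}\label{l:formal}
For every interior time $t$, we have $\partial_j\notin E(t)$.
\end{lemma}

\begin{proof}
A change of the origin of time transforms the $Z_i$ by a fixed diffeomorphism which preserves $\partial_j$. So we can assume $t=0$. Suppose that the vector field
\[
W=\sum_i\sum_{b<k}c_{ib}\,\partial_t^bZ_i(0),\qquad c_{ib}\in\R,
\]
equals $\partial_j$ at the origin. Its coefficients do not depend on $j$, so $e^{rW}(0)=(0,r)$. By \eqref{eq:g},
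\begin{equation}\label{eq:descent}
g^+(0,e^{rW}(0))=-r .
\end{equation}
Neither $W$ nor $g^+(0,\cdot)$ changes if we replace the reference control with the Taylor polynomial $\bar u$ of degree $k$ of $u$. For small $\tau$, this polynomial satisfies \eqref{eq:H} with $a=\tau^k$. We apply Theorem~\ref{t:flat} with a fixed $\eps$, so that $\ell=\eps^{-1/4}\tau^{k+1}$. By \eqref{eq:W}, there is $c>0$ independent of $\tau$ such that $c\,\ell\tau^{k-1}W=\widehat V$ for some $V\in\h_1$ with $|V|<1$. Then (b) and \eqref{eq:descent} give $c\,\ell\tau^{k-1}\le\ell^2/\tau$, that is $c\le\eps^{-1/4}\tau$. This is false for small $\tau$.
\end{proof}

The dimension of $E(t)$ is lower semicontinuous, so it is locally constant on an open dense set. There $E$ is a smooth bundle whose sections are stable under differentiation, and hence $E$ is locally constant. On an interval where it is constant, Lemma~\ref{l:formal} gives a covector $(\xi,-1)$ which annihilates $E$. Applying it to $Z_i(t)|_{z=0}$, we get \eqref{eq:normal}. This completes the proof of Theorem~\ref{t:smooth}.\hfill\qed

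\section{Normality: proof of Theorem~\ref{t:normal}}

Let the structure be analytic, and let $\gamma$ be a unit speed minimizer with control $u$. By Theorem~\ref{t:smooth}, on some interval it coincides with a normal curve $\bar\gamma:\R\to M$. The control $\bar u$ of $\bar\gamma$ is analytic. We show that $\gamma$ cannot leave $\bar\gamma$.

\begin{prop}\label{p:continue}
If $\gamma=\bar\gamma$ on $[-t_0,0]$ for some $t_0>0$, and $0$ is not the final time of $\gamma$, then $\gamma=\bar\gamma$ in a neighbourhood of $0$.
\end{prop}

We apply this, and its time reversal, at the ends of a maximal interval of coincidence. We get $\gamma=\bar\gamma$ everywhere, so $\gamma$ is normal and analytic. Two analytic curves which agree on an interval are equal, so there is no branching. Thus Theorem~\ref{t:normal} follows from the proposition.

\begin{proof}
Reduce $t_0$ so that $\bar\gamma|_{[-t_0,t_0]}$ is minimizing and lies well inside the domain of a function $S$ as in \eqref{eq:calib}. We apply the construction of Section~\ref{s:moving} to this arc of $\bar\gamma$, with reference control $\bar u$. Since $S$ is $1$-Lipschitz on a neighbourhood of the arc, we have $f^-\le S\le f^+$ near $\bar\gamma(0)$.

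\emph{Step 1: arbitrarily thin boxes.} Let $s=2s_0+1$. The $(s+1)$-jets of vector fields at $z=0$ form a finite-dimensional space. Choose $J$ such that the jets of the fields $\partial_t^bZ_i(0)$ with $b\le J$ span the same subspace as those with $b$ arbitrary. By analyticity, the jet of $Z_i(t)$ lies in this subspace for all small $t$. Hence
\[
Z_i(t)=\sum_{b\le J}\frac{t^b}{b!}\partial_t^bZ_i(0)+t^{J+1}\sum_{i',\,b\le J}r_{ii'b}(t)\,\partial_t^bZ_{i'}(0)+O(|z|^{s+2}),
\]
with smooth functions $r_{ii'b}$ and a smooth remainder. This is the only use of analyticity in this proof.

It follows that, for $0<\ell\le\tau$ small, \eqref{eq:approx} holds with $\delta=\ell$ and with a frame $A^\tau$ which is independent of $\ell$ and tends to $A^0$ in $C^\infty$ as $\tau\to0$. Lemma~\ref{l:lift} gives a pair $G^\pm$ with error $C\tau$, where $C$ does not depend on $\ell$.

\emph{Step 2: $G^+$ is small on most of the box.} Define $g^0$ by \eqref{eq:g}, with $S$ in place of $f^\pm$. It is smooth, it solves $\partial_tg^0=-\frac12|Zg^0|^2$, and both $g^0$ and $Zg^0$ vanish at $z=0$. Hence the differential of $g^0(t,\cdot)$ at $0$ is independent of $t$, and it annihilates all the vectors $W_{ib}(0)$. Up to $O(\ell^2)$, the point $\Theta(h,\zeta)$ is a bounded linear combination of these vectors. So $g^0=O(\ell^2)$ on the image of $\Theta$. From $g^-\le g^0\le g^+$ we obtain $G^+\ge-C\tau$ and $G^-\le C\tau$.

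The pair is thus $\sqrt\tau$-flat with respect to $p=0$. Proposition~\ref{p:blow} applies to every sequence with $\ell\le\tau\to0$. It shows that the measure of
\[
\Sigma=\{(t,h)\in Q\mid\textstyle\sup_\zeta G^+(t,h,\zeta)>1\}
\]
tends to zero as $\tau\to0$, uniformly in $\ell\le\tau$.

\emph{Step 3: a pointwise bound.} Consider the system $\dot h=\sum v_iA_i^\tau(t)$ on $[-1/4,0]$, with $h(0)=e$. We claim that there is $m_0>0$ such that, for small $\tau$, the trajectories which stay in $B_{1/2}$ and have $\int|v|^2\le1$ start from a set $\Omega$ of measure at least $m_0$.

Indeed, the values of the $A_i^0$ at any $J+1$ distinct times span $\h_1$. Consider ordered products of one-parameter subgroups generated by these values, along a decreasing sequence of times. As in the proof of Chow's theorem, the maximal rank of the product map increases with each block of $J+1$ times, until it is full. Replacing each factor with a short pulse, we get a finite-dimensional space of controls on which $v\mapsto h(-1/4)$ has a regular point. By the dilations of $H$, this point can be taken arbitrarily small. The claim follows because $A^\tau\to A^0$.

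Fix $\tau$ so small that, in addition, $\Sigma$ has measure less than $m_0/4$ for all $\ell\le\tau$. Let $t_1\in[0,1)$, $h_1\in B_{1/2}$ and $|\zeta_1|\le1/2$. The set $(-1/2,-1/4)\times h_1\Omega$ is not contained in $\Sigma$. Hence some trajectory of $\sum v_i\sZ_i$, with $v$ supported in $[-1/4,0]$ and $\int|v|^2\le1$, joins a point where $G^+\le1$ to $(t_1,h_1,\zeta_1)$. It stays in $Q\times U$, because $R=O(\ell)$. By \eqref{eq:cost},
\begin{equation}\label{eq:upper}
G^+(t_1,h_1,\zeta_1)\le3/2\qquad\text{for all }\ell\le\tau .
\end{equation}

\emph{Step 4: conclusion.} Fix $K\ge1$ so large that trajectories from $(e,0)$ with $\int|v|\le1/K$ stay in $B_{1/2}\times\{|\zeta|\le1/2\}$. Let $0<t_1<1/(3K^2)$ be such that $\gamma$ is defined on $[0,\tau t_1]$. Suppose that
\[
\ell:=K\int_0^{\tau t_1}|u-\bar u|
\]
is positive. Note that $\ell\le2K\tau t_1\le\tau$. The control $v$ of \eqref{eq:v} satisfies $\int_0^{t_1}|v|=1/K$, so its trajectory ends at a point $(t_1,h_1,\zeta_1)$ where \eqref{eq:upper} holds.

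On the other hand, $\gamma$ is a minimizer through $\bar\gamma(-t_0)$, so $f^+(\gamma(t))=t$ for $t\geq 0$. Thus equality holds in \eqref{eq:cost} for $G^+$ along this trajectory. By the Cauchy-Schwarz inequality,
\[
G^+(t_1,h_1,\zeta_1)=\frac12\int_0^{t_1}|v|^2\ge\frac1{2K^2t_1}>\frac32 .
\]
This contradiction shows that $u=\bar u$ a.e.\ on $[0,\tau t_1]$.
\end{proof}

\section{Cut locus and optimal transport}

\subsection{Minimizing Sard property: proof of Theorem~\ref{t:sard}}
By Theorem~\ref{t:normal}, every minimizer from $x$ has the form $t\mapsto\exp_x(t\xi)$. If it is abnormal, or if its endpoints are conjugate, then $\xi$ is a critical point of $\exp_x$. This map is analytic, so its critical values lie in a countable union of submanifolds of dimension at most $n-1$.

The remaining points of $\cut(x)\setminus\{x\}$ lie outside the closed set $\Abn(x)$ and are reached by at least two minimizers. Outside $\Abn(x)\cup\{x\}$, the function $d^2(x,\cdot)$ is locally semiconcave \cite{CR}, and the minimizer is unique wherever it is differentiable \cite[Lemma~2.15]{Ri2}. The non-differentiability set of a semiconcave function is countably $(n-1)$-rectifiable \cite[Ch.~4]{CS}.\hfill\qed

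\subsection{Equivalence: proof of Theorem~\ref{t:equiv}}
Assume (ii). Then the cut loci are negligible by Theorem~\ref{t:sard}, and $\beta_t\ge t^N$ by definition. This is (i).

Assume (i), and fix $x$ and $t\in(0,1)$. Let $\phi_t(y)$ be the $t$-intermediate point between $x$ and $y$. The map $\phi_t$ is smooth on $M\setminus\cut(x)$. It is also injective there. Indeed, if $\phi_t(y)=\phi_t(y')$, then the two minimizers agree on $[0,t]$ by uniqueness, and hence on $[0,1]$ since they are normal and analytic. By the area formula, the Jacobian of $\phi_t$ with respect to $\mis$ is $\beta_t(x,\cdot)$, and so $(\phi_t)_\sharp\mis\le t^{-N}\mis$. This is $\MCP(0,N)$ in the sense of \cite{Oh}. By Theorem~\ref{t:normal}, the space is non-branching. For essentially non-branching $\MCP(0,N)$ spaces, statement (iii) is a theorem of Cavalletti and Mondino \cite[Thm.~1.1]{CM}.

Finally, assume (iii). Let $B$ be compact with positive measure, let $\mu_0$ be the normalized restriction of $\mis$ to $B$, and let $\mu_1=\delta_x$. Then $\mu_{1-t}$ is concentrated on $Z_t(x,B)$ and has density at most $t^{-N}/\mis(B)$. This gives \eqref{eq:MCP} for compact sets, and (ii) follows by inner regularity.\hfill\qed

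\begin{thebibliography}{LMOPV}

\bibitem[AG]{AG} U. Abresch and D. Gromoll, \emph{On complete manifolds with nonnegative Ricci curvature}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Ag]{Ag} A. Agrachev, \emph{Some open problems}, in Geometric control theory and sub-Riemannian geometry, Springer INdAM Ser. 5, 2014.

\bibitem[ABB]{ABB} A. Agrachev, D. Barilari and U. Boscain, \emph{A comprehensive introduction to sub-Riemannian geometry}, Cambridge Univ. Press, 2020.

\bibitem[BaR]{BaR} Z. Badreddine and L. Rifford, \emph{Measure contraction properties for two-step analytic sub-Riemannian structures and Lipschitz Carnot groups}, Ann. Inst. Fourier 70 (2020).

\bibitem[BKS]{BKS} Z. Balogh, A. Krist\'aly and K. Sipos, \emph{Jacobian determinant inequality on corank 1 Carnot groups with applications}, J. Funct. Anal. 277 (2019).

\bibitem[BR]{BR} D. Barilari and L. Rizzi, \emph{Sub-Riemannian interpolation inequalities}, Invent. Math. 215 (2019).

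\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

\bibitem[BoR]{BoR} S. Borza and L. Rizzi, \emph{Failure of the measure contraction property via quotients in higher-step sub-Riemannian structures}, arXiv:2505.09681.

\bibitem[Ca]{Ca} S. Campanato, \emph{Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa 18 (1964).

\bibitem[CR]{CR} P. Cannarsa and L. Rifford, \emph{Semiconcavity results for optimal control problems admitting no singular minimizing controls}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).

\bibitem[CS]{CS} P. Cannarsa and C. Sinestrari, \emph{Semiconcave functions, Hamilton-Jacobi equations, and optimal control}, Birkh\"auser, 2004.

\bibitem[CM]{CM} F. Cavalletti and A. Mondino, \emph{Optimal maps in essentially non-branching spaces}, Commun. Contemp. Math. 19 (2017).

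\bibitem[CG]{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem[CJM+]{CJM} Y. Chitour, F. Jean, R. Monti, L. Rifford, L. Sacchelli, M. Sigalotti and A. Socionovo, \emph{Not all sub-Riemannian minimizing geodesics are smooth}, preprint, 2025.

\bibitem[De]{De} Q. Deng, \emph{H\"older continuity of tangent cones in $\mathrm{RCD}(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).

\bibitem[HL]{HL} E. Hakavuori and E. Le Donne, \emph{Non-minimality of corners in subriemannian geometry}, Invent. Math. 206 (2016).

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).

\bibitem[Je]{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).

\bibitem[LLNPR]{LLNPR} E. Le Donne, A. Lerario, L. Nalon, N. Paddeu and L. Rizzi, \emph{Sard property for rank 2 polarizations in metabelian Lie groups}, arXiv:2607.12530.

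\bibitem[LMOPV]{LMOPV} E. Le Donne, R. Montgomery, A. Ottazzi, P. Pansu and D. Vittone, \emph{Sard property for the endpoint map on some Carnot groups}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

\bibitem[Mo]{Mo} R. Montgomery, \emph{Abnormal minimizers}, SIAM J. Control Optim. 32 (1994).

\bibitem[NSW]{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985).

\bibitem[Oh]{Oh} S. Ohta, \emph{On the measure contraction property of metric measure spaces}, Comment. Math. Helv. 82 (2007).

\bibitem[Ri1]{Ri1} L. Rifford, \emph{Ricci curvatures in Carnot groups}, Math. Control Relat. Fields 3 (2013).

\bibitem[Ri2]{Ri2} L. Rifford, \emph{Sub-Riemannian geometry and optimal transport}, Springer, 2014.

\bibitem[Ri3]{Ri3} L. Rifford, \emph{Subdifferentials and minimizing Sard conjecture in sub-Riemannian geometry}, J. \'Ec. polytech. Math. 10 (2023).

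\bibitem[RT]{RT} L. Rifford and E. Tr\'elat, \emph{Morse-Sard type results in sub-Riemannian geometry}, Math. Ann. 332 (2005).

\bibitem[RZ]{RZ} L. Rizzi and Y. Zhang, \emph{A two-step ideal sub-Riemannian structure with no measure contraction properties}, arXiv:2609.29698.

\bibitem[RSS]{RSS} T. Rossi, A. J. A. Schiavoni Piazza and A. Socionovo, \emph{Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds}, arXiv:2603.23068.

\bibitem[RS]{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).

\bibitem[Sa]{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem[Su]{Su} H. J. Sussmann, \emph{A regularity theorem for minimizers of real-analytic subriemannian metrics}, Proc. 53rd IEEE Conference on Decision and Control, 2014.

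\end{thebibliography}

\end{document}
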